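\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem,hyperref}

\title{Hyperfiniteness for amenable actions of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\fol}{\mathrm{fol}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\CO}{CO}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\asdim}{asdim}
\setlist[enumerate]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
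\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\begin{document}

\begin{abstract}
  We show that uniformly amenable Borel actions of closed subgroups of general linear
  groups over local fields have finite Borel asymptotic dimension. It follows that every
  Borel action of an almost connected amenable group is essentially hyperfinite, and that
  every topologically amenable action of a discrete subgroup of $\GL_n(\IR)$, such as the
  action of $\SL_n(\IZ)$ on full flags, is hyperfinite.
\end{abstract}

\maketitle

\section{Introduction}

An equivalence relation on a standard Borel space is \emph{hyperfinite} if it is the union
of an increasing sequence of Borel equivalence relations with finite classes. It is
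\emph{essentially hyperfinite} if it is Borel reducible to a hyperfinite one. We apply both
terms to an action when they apply to its orbit relation. By theorems of
Ornstein--Weiss~\cite{OW} and Connes--Feldman--Weiss~\cite{CFW}, amenability implies
hyperfiniteness once a null set has been discarded. Whether the null set is needed is a
central open problem about Borel equivalence relations. Weiss~\cite{Weiss} asked this for
actions of amenable groups, and Dougherty--Jackson--Kechris~\cite{DJK} asked whether a
relation that is hyperfinite almost everywhere for every measure is hyperfinite.
See~\cite{JKL} for background.

We give a positive answer to the locally compact version of the first question for all
almost connected groups. We give a positive answer to the second question for continuous
actions, with amenable stabilizers, of discrete subgroups of general linear groups. The
method comes from the work of Bartels and L\"uck~\cite{BL} on the Farrell--Jones conjecture
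for totally disconnected groups.

\subsection{Known cases}
All Borel actions are essentially hyperfinite for compactly generated groups of polynomial
growth~\cite{JKL}, for countable abelian groups~\cite{GJ}, for locally compact abelian
groups~\cite{Cotton}, for countable locally nilpotent groups~\cite{SS} and for polycyclic
groups~\cite{CJMST}. The last result rests on Borel asymptotic dimension, which is shown
in~\cite{CJMST} to be finite for free actions of many countable solvable groups. Further
growth conditions that imply hyperfiniteness are given in~\cite{GMRS}. These results do not
cover connected solvable Lie groups in general. Even for the conjugation action of a
connected amenable Lie group on its discrete subgroups, essential hyperfiniteness is part of
a recent conjecture of Bergfalk and Smythe~\cite{BS}.

For non-amenable groups the closest result is due to Naryshkin and Vaccaro~\cite{NV2}. They
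prove that a uniform version of amenability implies hyperfiniteness for treeable relations,
and deduce a positive answer to the second question for free continuous actions of virtually
free groups on $\sigma$-compact Polish spaces. Hyperfiniteness is also known for the action
of a hyperbolic group on its boundary~\cite{MS,NV1} and for bounded-to-one actions of
commutative monoids~\cite{SWY,WYZ}.

\subsection{The setup}\label{subsec:setup}
Locally compact groups and spaces are assumed to be Hausdorff and second countable. A
\emph{Borel $G$-space} is a standard Borel space with a Borel action of $G$. We fix local
fields $k_1,\dots,k_l$, archimedean or not and of any characteristic, and a product
\[
  L = \GL_{n_1}(k_1) \times \dots \times \GL_{n_l}(k_l).
\]
We call a locally compact group \emph{linear} if it is isomorphic to a closed subgroup of
such a product.

\subsection{Uniform amenability}
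Let $X$ be a Borel $G$-space and let $Y \subseteq X$ be Borel, not necessarily invariant.
The action is \emph{uniformly amenable on $Y$} if for every compact $M \subseteq G$ and every
$\e > 0$ there are a compact $K \subseteq G$ and a Borel map $Y \to \Prob(K)$,
$y \mapsto m_y$, such that
\[
  \| m_{gy} - g m_y \| < \e \qquad \text{whenever $g \in M$ and $y, gy \in Y$.}
\]
The norm is total variation. If $G$ is amenable, then Reiter's condition shows that every
action is uniformly amenable on $Y = X$, with $m_y$ independent of $y$.

A continuous action on a locally compact space $X$ is \emph{topologically amenable} if there
is a net of weak$^*$-continuous maps $m^i \colon X \to \Prob(G)$ with
$\|m^i_{gx} - g m^i_x\| \to 0$ uniformly on compact subsets of $G \times X$,
see~\cite{AD}. Such an action is uniformly amenable on every compact $Y \subseteq X$.
Indeed, by Dini's theorem the $m^i_y$ with $y \in Y$ give almost full mass to one compact
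subset of $G$, and we can restrict them to this subset and normalize.

\subsection{Borel asymptotic dimension}
We write $\asdim_B(Y) \le N$ if for every compact $M \subseteq G$ there are a compact
$K \subseteq G$ and a Borel equivalence relation $F$ on $Y$ such that the class of each
$y \in Y$ lies in $Ky$, and such that for each $x \in X$ the set $Mx \cap Y$ meets at most
$N+1$ classes. For discrete $G$ and $Y = X$ this is the notion introduced in~\cite{CJMST}.

\subsection{Statement of main result}

\begin{theorem}[Main Theorem]\label{thm:main}
  There is $N \in \IN$, depending only on $L$, with the following property. Let $G$ be a
  closed subgroup of $L$, let $X$ be a Borel $G$-space and let $Y \subseteq X$ be Borel. If
  the action is uniformly amenable on $Y$, then $\asdim_B(Y) \le N$.
\end{theorem}

The action need not be free, and $G$ need not be compactly generated.

\begin{corollary}[Amenable actions]\label{cor:actions}
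  Let $G$ be linear. Suppose that the Borel $G$-space $X$ is the union of an increasing
  sequence of Borel sets, on each of which the action is uniformly amenable. Then the action
  is essentially hyperfinite, and it is hyperfinite if $G$ is discrete. This applies to all
  topologically amenable actions on locally compact spaces.
\end{corollary}

\begin{corollary}[Amenable groups]\label{cor:groups}
  Let $G$ be an amenable locally compact group that is almost connected or linear. Then
  every Borel action of $G$ is essentially hyperfinite.
\end{corollary}

In particular, conjugacy of closed subgroups of $G$ is essentially hyperfinite. This proves
the part of the conjecture from~\cite{BS} mentioned above.

\begin{corollary}[Homogeneous spaces]\label{cor:homogeneous}
  Let $G$ be linear, let $\Gamma \subseteq G$ be a discrete subgroup and let
  $H \subseteq G$ be a closed amenable subgroup. Then the action of $\Gamma$ on $G/H$ is
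  hyperfinite. For example, every discrete subgroup of $\GL_n(\IR)$ acts hyperfinitely on
  the space of full flags in $\IR^n$.
\end{corollary}

\begin{corollary}[Null sets]\label{cor:measure}
  Let $\Gamma$ be a discrete subgroup of $L$ that acts continuously and with amenable
  stabilizers on a locally compact space $X$. Suppose that for every Borel probability
  measure on $X$ the orbit relation is hyperfinite on a conull Borel set. Then it is
  hyperfinite.
\end{corollary}

\begin{remark}[Strategy of the proof of Theorem~\ref{thm:main}]
  We introduce a relative form of Borel asymptotic dimension, in which everything depends on
  a parameter from an auxiliary $L$-space $Z$ and has to be stable under small changes of
  this parameter. The Main Theorem is the case where $Z$ is a point. Amenability lets us pass
  from $Z$ to a bundle of probability measures over $Z$. A measure on a projective space
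  determines either boundedly many subspaces or boundedly many norms. After finitely many
  such steps we arrive at $Z = L/H$, where $H$ is block triangular and its diagonal part $V$
  acts by similarities. Here we contract the unipotent part of $H$, so that all errors lie
  almost along $V$-orbits, and we absorb them in a long thin cover.
\end{remark}

\begin{remark}[Sources of the ideas]
  The last step is the key idea of~\cite{BL}. There the errors of an almost equivariant map
  are measured by a $V$-foliated distance $(\beta,\eta)$ in the group, with the length
  $\beta$ chosen before the thickness $\eta$. They are controlled using long thin covers of
  a quotient of the flow space, on which the flow need not be free. Long thin covers for
  flows go back to~\cite{BLR,KR}, and a version for discrete virtually nilpotent groups is
  in~\cite{HW}. We need them for non-discrete $V$ of higher rank on spaces without a
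  topology, and construct them in Section~\ref{sec:covers}. The use of general position for
  such purposes is familiar from~\cite{Lin,BLR}. The analysis of measures is a uniform
  version of the reduction of amenable cocycles due to Furstenberg~\cite{Fur} and
  Zimmer~\cite[Sec.~3.2]{Zimmer}. The passage from finite dimension to hyperfiniteness is
  taken from~\cite{CJMST}, and a uniform amenability hypothesis appears in~\cite{NV2}.
\end{remark}

\begin{remark}[About the hypotheses]
  Weiss's question for arbitrary countable amenable groups is not settled here. We also do
  not know whether Corollary~\ref{cor:actions} holds if the $m_y$ are only required to
  become equivariant pointwise. The proof gives an explicit but very large value for $N$.
\end{remark}

\begin{remark}[Back to countable groups]
  A finitely generated subgroup of $\GL_n$ over a global field is discrete in the product
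  over finitely many completions. So all our results apply to such groups. If the group is
  amenable, for instance polycyclic, then all its Borel actions have finite Borel asymptotic
  dimension. The corresponding statement in~\cite{CJMST} assumes that the action is free.
\end{remark}

\setcounter{tocdepth}{1}
\tableofcontents

\section{The group $L$}\label{sec:L}

\subsection{A length function}
We give $k^n$ the Euclidean norm if $k$ is $\IR$ or $\IC$, and the maximum norm for the
normalized absolute value otherwise. For a tuple of matrices, $\|\cdot\|$ is the largest of
their operator norms. For $g \in L$ and $s > 0$ set
\[
  |g| := \log\bigl(1 + \max\{\|g-1\|, \|g^{-1}-1\|\}\bigr), \qquad
  B_s := \{ g \in L \mid |g| < s \}.
\]
The $B_s$ are open, symmetric and relatively compact, and they form a neighborhood basis of
the unit $e$. We fix a Haar measure on $L$. It is invariant on both sides.

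\begin{lemma}\label{lem:length}\
  \begin{enumerate}
  \item We have $|gh| \le |g| + |h|$;
  \item\label{length:conj} we have $|ghg^{-1}| \le \|g\| \|g^{-1}\| \cdot |h|$;
  \item\label{length:vol} there are $\alpha \in \IN$ and $c_0 > 0$ with
    $\vol(B_s) \ge c_0 s^\alpha$ for $0 < s \le 1$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The first assertion follows from $1 + \|gh-1\| \le (1+\|g-1\|)(1+\|h-1\|)$, and the second
  from $\log(1+\kappa t) \le \kappa \log(1+t)$ for $\kappa \ge 1$. For the third, $B_s$
  contains all $g$ with $\|g-1\| \le s/4$, and on this set Haar measure is comparable to the
  additive Haar measure on matrices, uniformly in $s \le 1$.
\end{proof}

\subsection{Block subgroups}\label{subsec:blocks}
Decompose each $k_a^{n_a}$ into \emph{blocks}, i.e., into subspaces spanned by consecutive
standard basis vectors, and declare some of the blocks to be \emph{marked}. For a block $W$
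let $\CO(W) \subseteq \GL(W)$ be the group of all maps that multiply the norm by a constant.
The \emph{block subgroup} $H \subseteq L$ given by these data consists of the block upper
triangular elements whose diagonal entry at each marked block $W$ lies in $\CO(W)$. We regard
the data as part of $H$. The \emph{complexity} of $H$ is the sum of $(\dim W)^2$ over the
unmarked blocks. Note that $L$ itself is a block subgroup.

Suppose that $H$ has complexity $0$, with blocks $W_1,\dots,W_r$. Then $H = H^u \rtimes V$,
where $H^u$ is the block unipotent subgroup and $V = \prod_j \CO(W_j)$. The homomorphism
$\chi \colon V \to \IR^r$, $(v_j) \mapsto (\log \|v_j\|)$, is proper. So the symmetric sets
\[
  A_\beta := \chi^{-1}\bigl([-\beta,\beta]^r\bigr)
\]
are compact and exhaust $V$. We have $A_\beta A_\beta \subseteq A_{2\beta}$. Subdividing
$[-2\beta,2\beta]^r$ into cubes of side $\beta$ gives the following.

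\begin{lemma}\label{lem:pigeon}
  In any family of more than $4^r$ elements of $A_{2\beta}$ there are two members $v,v'$
  with $v (v')^{-1} \in A_\beta$.
\end{lemma}

\subsection{Foliated distance in $X$}
Let $X$ be a Borel $L$-space. Set
\[
  d_X(x,x') := \inf \{ |g| \mid gx = x' \} \in [0,\infty].
\]
By Lemma~\ref{lem:basics}~\ref{basics:model} this is a Borel extended metric. Its open balls
are the sets $B_s x$. For $V$ as above we write $d_{V\text{-}\fol}(x,x') < (\beta,\eta)$ if
$d_X(vx,x') < \eta$ for some $v \in A_\beta$, and we put
\[
  U^\fol_{\beta,\eta}(x) := \{ x' \mid d_{V\text{-}\fol}(x,x') < (\beta,\eta) \}
  = B_\eta A_\beta x.
\]

\section{Factorization over the spaces $L/H$}\label{sec:factorization}

We deduce Theorem~\ref{thm:main} from two results whose proofs occupy
Sections~\ref{sec:contraction} to~\ref{sec:measures}. Fix a Borel $L$-space $X$ and a Borel
set $Y \subseteq X$. An \emph{$L$-space} is a locally compact space with a continuous action
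of $L$.

\subsection{Multiplicity}

\begin{definition}\label{def:mult}
  Let $Z$ be an $L$-space. A \emph{labeling over $Z$} is a Borel map
  $p \colon Y \times Z \to X$ for which $d_X(y,p(y,z))$ is bounded. For $M \subseteq L$,
  $x \in X$ and $U \subseteq Z$ set
  \[
    p[M,x,U] := \{ p(gx,gz') \mid g \in M,\ gx \in Y,\ z' \in U \}.
  \]
  We say that $p$ is \emph{$(M,N)$-fine at $z$} if $z$ has an open neighborhood $U$ such that
  $p[M,x,U]$ has at most $N$ elements for every $x \in X$. We call $U$ a \emph{witness}.

  For an invariant subset $T \subseteq Z$ let $\mult(T;Z) \in \IN \cup \{\infty\}$ be the
  least $N$ such that for all compact $M \subseteq L$ and all compact $C \subseteq T$ some
  labeling over $Z$ is $(M,N)$-fine at every point of $C$. Put $\mult(Z) := \mult(Z;Z)$.
\end{definition}

Enlarging $M$ strengthens the condition, so we always assume $e \in M$.

\begin{remark}[Quantifiers]
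  The order of choices in $\mult(T;Z) \le N$ is
  \[
    \forall M, C \;\; \exists p \;\; \forall z \in C \;\; \exists U \;\; \forall x.
  \]
\end{remark}

\subsection{Complexity zero}

\begin{theorem}\label{thm:zero}
  If $H$ is a block subgroup of complexity $0$ with $r$ blocks, then
  $\mult(L/H) \le 4^r(2\alpha+1)$.
\end{theorem}

This does not require amenability. The proof is in Section~\ref{sec:contraction}.

\subsection{Reducing the complexity}
Let $H$ be a block subgroup with an unmarked block $W$ of dimension $n$. For $1 \le d < n$ let
$H_d$ arise from $H$ by splitting $W$ into unmarked blocks of dimensions $d$ and $n-d$. Let
$H_n$ arise by marking $W$. Every $H_d$ has smaller complexity than $H$.

\begin{theorem}\label{thm:step}
  There is $\kappa \in \IN$, depending only on $W$, such that
  \[
    \mult(L/H) \le \kappa \sum_{d=1}^n \mult(L/H_d)
  \]
  whenever the action is uniformly amenable on $Y$.
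\end{theorem}

The proof is in Section~\ref{sec:three}.

\subsection{Proof of Main Theorem using Theorems~\ref{thm:zero} and~\ref{thm:step}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $X' = L \times_G X$ be the induced Borel $L$-space, see
  Lemma~\ref{lem:basics}~\ref{basics:induced}. An element of $L$ that moves a point of $Y$
  into $Y$ belongs to $G$. Hence the action of $L$ on $X'$ is uniformly amenable on $Y$. We
  apply Theorems~\ref{thm:zero} and~\ref{thm:step} to $Y \subseteq X'$. Induction on the
  complexity bounds $\mult(L/H)$, for each block subgroup $H$, by a number depending only on
  $L$ and $H$. Let $N+1$ be this number for $H = L$.

  Let $M \subseteq G$ be compact. As $L/L$ is a point, we obtain $s > 0$ and a Borel map
  $p \colon Y \to X'$ such that $p(y) \in B_s y$ for all $y$, and $p$ takes at most $N+1$
  values on each set $Mx \cap Y$. Define $F$ by $p(y) = p(y')$. The class of $y$ is contained
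  in $Ky$ for the compact set $K := G \cap \overline{B_{2s}}$.
\end{proof}

\section{Contracting the unipotent part}\label{sec:contraction}

Let $H = H^u \rtimes V$ have complexity $0$ and $r$ blocks.

\begin{theorem}[Long thin covers]\label{thm:covers}
  Let $X$ be a Borel $L$-space. For every $\beta > 0$ there are $\eta > 0$ and a Borel map
  $q \colon X \to X$ such that
  \begin{enumerate}
  \item $d_X(x,q(x))$ is bounded;
  \item $q$ takes at most $4^r(2\alpha+1)$ values on each set $U^\fol_{\beta,\eta}(x)$.
  \end{enumerate}
\end{theorem}

This is proved in Section~\ref{sec:covers}.

\begin{proof}[Proof of Theorem~\ref{thm:zero} using Theorem~\ref{thm:covers}]
  Let $M \subseteq L$ and $C \subseteq L/H$ be compact. Let $C'$ be a compact neighborhood
  of $MC$. Choose a compact $\Sigma \subseteq L$ that projects onto $C'$, and a Borel section
  $\sigma \colon C' \to \Sigma$. The set $H \cap \Sigma^{-1} M \Sigma \overline{B_1}$ is
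  compact. So it is contained in $K^u A_\beta$ for some compact $K^u \subseteq H^u$ and some
  $\beta$. Let $\eta$ and $q$ be given by Theorem~\ref{thm:covers}.

  Consider $a \in V$ acting on each block $W_j$ by a scalar $a_j$. It commutes with $V$, and
  conjugation by $a$ multiplies the $(i,j)$-entry of a block matrix by $a_i/a_j$. We can
  therefore choose $a$ with $a K^u a^{-1} \subseteq B_{\eta/2}$. Define a labeling by
  \[
    p(y,z) := q\bigl(a \sigma(z)^{-1} y\bigr) \quad \text{for } z \in C', \qquad
    p(y,z) := y \quad \text{for } z \notin C'.
  \]

  Let $z \in C$. Set $U := \{\sigma(z) u H \mid u \in B_\e\}$, where $\e \le 1$ is so small
  that $MU \subseteq C'$ and $v a B_\e a^{-1} v^{-1} \subseteq B_{\eta/2}$ for all
  $v \in A_\beta$. Let $g \in M$ and $z' = \sigma(z)uH \in U$. The element
  $\sigma(gz')^{-1} g \sigma(z) u$ lies in $H \cap \Sigma^{-1} M \Sigma B_1$, so it equals
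  $hv$ with $h \in K^u$ and $v \in A_\beta$. For every $x \in X$ we get
  \[
    a \sigma(gz')^{-1} g x
    = (a h a^{-1}) \, (v a u^{-1} a^{-1} v^{-1}) \, v \, a \sigma(z)^{-1} x
    \; \in \; U^\fol_{\beta,\eta}\bigl(a \sigma(z)^{-1} x\bigr).
  \]
  Thus $p[M,x,U]$ has at most $4^r(2\alpha+1)$ elements.
\end{proof}

\section{Three properties of the multiplicity}\label{sec:three}

We state three properties of $\mult$ and one fact about measures, and derive
Theorem~\ref{thm:step} from them. Let $W$ be an unmarked block of $H$ and $n := \dim W$. The
group $H$ surjects onto $\GL(W)$, and so it acts on the compact space
$\calp := \Prob(\IP(W))$.

\subsection{Averaging}

\begin{proposition}\label{prop:averaging}
  If the action is uniformly amenable on $Y$, then
  \[
    \mult(L/H) \le \mult(L \times_H \calp).
  \]
\end{proposition}

This is the only place where amenability enters the proof of the Main Theorem.

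\subsection{Unions}

\begin{proposition}\label{prop:union}
  Let $T_0 \subseteq T$ be closed invariant subsets of an $L$-space $Z$. Then
  $\mult(T;Z) \le \mult(T_0;Z) + \mult(T \setminus T_0;Z)$.
\end{proposition}

\subsection{Correspondences}
Suppose that a group acts continuously on metrizable spaces $T$ and $Z'$. A
\emph{$\kappa$-correspondence} from $T$ to $Z'$ is a diagram
$T \xleftarrow{\pi} Q \xrightarrow{\varphi} Z'$ of continuous equivariant maps of metrizable
spaces such that preimages of compact sets under $\pi$ are compact, and each fiber of $\pi$ is
non-empty and has at most $\kappa$ points.

\begin{proposition}\label{prop:corr}
  Let $Z$ and $Z'$ be $L$-spaces and let $T \subseteq Z$ be invariant. If there is a
  $\kappa$-correspondence from $T$ to $Z'$, then $\mult(T;Z) \le \kappa \cdot \mult(Z')$.
\end{proposition}

These three propositions are proved in Section~\ref{sec:proofs-three}.

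\subsection{The structure of $\calp$}
For $d < n$ let $J_d \subseteq \GL(W)$ be the stabilizer of the span of the first $d$ basis
vectors, and let $J_n := \CO(W)$.

\begin{proposition}\label{prop:measures}
  There are $\kappa \in \IN$ and closed $\GL(W)$-invariant sets
  \[
    \emptyset = \calp_0 \subseteq \calp_1 \subseteq \dots \subseteq \calp_n = \calp
  \]
  such that for $1 \le d \le n$ there is a $\kappa$-correspondence from
  $\calp_d \setminus \calp_{d-1}$ to $\GL(W)/J_d$.
\end{proposition}

This is proved in Section~\ref{sec:measures}.

\subsection{Proof of Theorem~\ref{thm:step} using Propositions~\ref{prop:averaging}
  to~\ref{prop:measures}}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
  Set $\widehat Z := L \times_H \calp$ and $T_d := L \times_H \calp_d$. The $T_d$ are closed
  and invariant. As $H_d$ is the preimage of $J_d$ in $H$, we have
  $L \times_H (\GL(W)/J_d) = L/H_d$. The functor $L \times_H -$ preserves properness of maps
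  and the sizes of fibers. So it turns the correspondences of
  Proposition~\ref{prop:measures} into $\kappa$-correspondences from $T_d \setminus T_{d-1}$
  to $L/H_d$. Propositions~\ref{prop:averaging}, \ref{prop:union} and~\ref{prop:corr} now
  give
  \[
    \mult(L/H) \le \mult(\widehat Z)
    \le \sum_{d=1}^n \mult(T_d \setminus T_{d-1};\widehat Z)
    \le \kappa \sum_{d=1}^n \mult(L/H_d). \qedhere
  \]
\end{proof}

\section{Long thin covers}\label{sec:covers}

In this section we prove Theorem~\ref{thm:covers}. We place markers greedily on $2\alpha+1$
levels. Markers on the same level are kept apart along $V$-orbits, and each marker covers its
$A_\beta$-translates. A point can be refused by a level and still be uncovered only if it is
very close to the boundary of a set covered on that level. We arrange that no point is very
close to $2\alpha+1$ boundaries. Metric notions in $X$ refer to $d_X$.

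\subsection{Constants and centers}
Fix $\beta$. By Lemma~\ref{lem:length}~\ref{length:conj} there is $\lambda \ge 1$ such that
every $v \in A_{2\beta}$ acts on $X$ as a $\lambda$-Lipschitz map. Set
\[
  b := \max \{ |v| \mid v \in A_{\beta} \}, \qquad R := b+5,
\]
and choose $n_0$ such that $B_R$ is covered by $n_0$ right translates of $B_1$. By
Lemma~\ref{lem:centers} there are Borel sets $S_0,\dots,S_{D-1} \subseteq X$ such that
$X = \bigcup_\gamma B_1 S_\gamma$, and distinct points of the same $S_\gamma$ have distance
greater than $2R$.

Let $I := (2\alpha+1)D$. Write each $i \in \{1,\dots,I\}$ as
$i = (2\alpha+1)\gamma(i) + \ell(i)$ with $0 \le \gamma(i) < D$ and
$1 \le \ell(i) \le 2\alpha+1$. We call $\ell(i)$ the \emph{level} of $i$.

\subsection{The markers}
By induction on $i$ we will choose numbers $1/4 = s_0 \ge s_1 \ge \dots \ge s_I > 0$ and Borel
functions $\delta_i \colon S_{\gamma(i)} \to [s_i,2s_i]$. They determine, for
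$c \in S_{\gamma(i)}$,
\begin{align*}
  E_{i,c} &:= \{ x \in B_1 c \mid \theta_j(x) > 3\lambda s_i
            \text{ for all $j < i$ with $\ell(j) = \ell(i)$} \}, \\
  \psi_{i,c}(x) &:= \inf_{v \in A_\beta} d_X(vx,E_{i,c}) \in [0,\infty], \\
  \theta_i(x) &:= \min \Bigl\{ 1, \ \inf_{c \in S_{\gamma(i)}}
            \bigl(\psi_{i,c}(x) - \delta_i(c)\bigr) \Bigr\} \in [-1,1].
\end{align*}
Here $E_{i,c}$ and $\psi_{i,c}$ depend on $s_i$ but not on $\delta_i$. Each $\theta_i$ is
$\lambda$-Lipschitz. Moreover
\begin{equation}\label{eq:local}
  \psi_{i,c}(x) < 2 \quad \implies \quad d_X(x,c) < b+3.
\end{equation}
Consequently $\theta_i = \min\{1,\psi_{i,c} - \delta_i(c)\}$ on $B_R c$, and $\theta_i = 1$
outside $B_{b+3} S_{\gamma(i)}$.

All these objects are Borel, by induction. Indeed, $\{(c,x) \mid x \in E_{i,c}\}$ is Borel if
the earlier $\theta_j$ are. We have $\psi_{i,c}(x) < s$ if and only if $uvx \in E_{i,c}$ for
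some $(u,v) \in B_s \times A_\beta$. As $E_{i,c}$ is $d_X$-open, it suffices to test a
countable dense set of pairs $(u,v)$. So $\psi_{i,c}(x)$ is Borel in $(c,x)$. Finally, the
unique $c \in S_{\gamma(i)}$ with $x \in B_R c$ is a Borel function of $x$ with Borel domain,
so $\theta_i$ is Borel.

\subsection{General position}

\begin{lemma}\label{lem:position}
  The $s_i$ and $\delta_i$ can be chosen such that for all $i$ and all $x \in X$ there are at
  most $2\alpha$ indices $j < i$ with $|\theta_j(x)| \le 3\lambda s_i$.
\end{lemma}

\begin{proof}
  Put $\Phi_i := \prod_{j \le i} |\theta_j|^{-1/2}$. Every factor takes values in
  $[1,\infty]$. Along with $s_i$ and $\delta_i$ we find constants $C_i$ with
  \begin{equation}\label{eq:potential}
    \int_{B_1} \Phi_i(gx) \, dg \le C_i \qquad \text{for all } x \in X.
  \end{equation}
  We start with $\Phi_0 = 1$ and $C_0 = \vol(B_1)$. Suppose that step $i-1$ is complete.

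  Choose $s_i \le s_{i-1}$ so small that
  $c_0 s_i^\alpha (4\lambda s_i)^{-(2\alpha+1)/2} > C_{i-1}$. If
  $|\theta_j(x)| \le 3\lambda s_i$ for $2\alpha+1$ indices $j < i$, then
  $|\theta_j| \le 4\lambda s_i$ on $B_{s_i}x$ for these $j$. Then
  $\Phi_{i-1} \ge (4\lambda s_i)^{-(2\alpha+1)/2}$ on $B_{s_i}x$. By
  Lemma~\ref{lem:length}~\ref{length:vol} this contradicts~\eqref{eq:potential} for $i-1$.
  So the assertion of the lemma holds for $i$.

  For $c \in S_{\gamma(i)}$ and $\delta \in [s_i,2s_i]$ set
  \[
    \Psi(c,\delta) := \int_{B_R} \Phi_{i-1}(gc) \,
    \bigl| \min\{1,\psi_{i,c}(gc) - \delta\} \bigr|^{-1/2} \, dg.
  \]
  This is a Borel function. For any $\psi \in [0,\infty]$ and $0 < s \le 1$ we have
  \[
    \frac{1}{s} \int_s^{2s} \bigl| \min\{1,\psi - \delta\} \bigr|^{-1/2} \, d\delta
    \le 1 + \frac{1}{s} \int_{-s/2}^{s/2} |t|^{-1/2} \, dt \le 4 s^{-1/2}.
  \]
  Also $\int_{B_R} \Phi_{i-1}(gc) \, dg \le n_0 C_{i-1}$ by~\eqref{eq:potential}. By
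  Tonelli's theorem the mean of $\Psi(c,\cdot)$ over $[s_i,2s_i]$ is at most
  $C_i := 4 n_0 C_{i-1} s_i^{-1/2}$. So for every $c$ the set of $\delta$ with
  $\Psi(c,\delta) \le C_i$ has positive measure. By
  Lemma~\ref{lem:basics}~\ref{basics:unif} we can choose a Borel function $\delta_i$ with
  $\Psi(c,\delta_i(c)) \le C_i$ for all $c$.

  It remains to check~\eqref{eq:potential} for $i$. If $\theta_i = 1$ on $B_1 x$, then the
  integral is at most $C_{i-1} \le C_i$. Otherwise~\eqref{eq:local} gives $x = hc$ with
  $c \in S_{\gamma(i)}$ and $|h| < b+4$. Then $B_1 h \subseteq B_R$, and the integral is at
  most $\Psi(c,\delta_i(c)) \le C_i$.
\end{proof}

We fix choices as in Lemma~\ref{lem:position}.

\begin{lemma}\label{lem:covering}
  For every $x \in X$ there is $i$ with $\theta_i(x) < 0$.
\end{lemma}

\begin{proof}
  Suppose that $\theta_i(x) \ge 0$ for all $i$. Choose $\gamma$ and $c \in S_\gamma$ with
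  $x \in B_1 c$, and let $i_0$ be the least index with $\gamma(i_0) = \gamma$. Let $i$ be one
  of the $2\alpha+1$ indices with $\gamma(i) = \gamma$. Then $x \notin E_{i,c}$, since
  otherwise $\theta_i(x) \le -\delta_i(c)$. So there is $j < i$ with $\ell(j) = \ell(i)$ and
  \[
    0 \le \theta_j(x) \le 3\lambda s_i \le 3\lambda s_{i_0}.
  \]
  Necessarily $j < i_0$. Different $i$ give $j$ of different levels. We obtain $2\alpha+1$
  such indices $j$, contradicting Lemma~\ref{lem:position} for $i_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:covers}}

\begin{proof}
  For $x \in X$ let $i(x)$ be the least $i$ with $\theta_i(x) < 0$. Let $q(x)$ be the unique
  $c \in S_{\gamma(i(x))}$ with $\psi_{i(x),c}(x) < \delta_{i(x)}(c)$. The map $q$ is Borel,
  and $d_X(x,q(x)) < b+3$ by~\eqref{eq:local}. Put $\eta := s_I/(2\lambda)$.

  Fix $x \in X$. We show that among the pairs $(i(x'),q(x'))$ with
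  $x' \in U^\fol_{\beta,\eta}(x)$ at most $4^r$ have a given level. This implies the theorem.

  Let $(i,c)$ be such a pair, coming from $x'$. There are $w,w' \in A_\beta$ with
  $d_X(wx,x') < \eta$ and $d_X(w'x',E_{i,c}) < \delta_i(c)$. So
  $v_{i,c} := w'w \in A_{2\beta}$ satisfies
  \begin{equation}\label{eq:near}
    d_X(v_{i,c} \, x, E_{i,c}) < \delta_i(c) + \lambda\eta \le 1.
  \end{equation}
  Suppose that more than $4^r$ pairs have the same level. By Lemma~\ref{lem:pigeon} there
  are two distinct ones, $(j,c')$ and $(i,c)$ with $j \le i$, such that
  $v_{j,c'} v_{i,c}^{-1} \in A_\beta$. If $j = i$, then~\eqref{eq:near} gives
  $d_X(c,c') < b+4$, so $c = c'$, which is excluded. Hence $j < i$. Put $y := v_{i,c} \, x$.
  From~\eqref{eq:near} for $(j,c')$ we get
  \[
    \theta_j(y) \le \psi_{j,c'}(y) - \delta_j(c') < \lambda\eta \le s_i/2.
  \]
  On the other hand, $\theta_j$ is $\lambda$-Lipschitz and exceeds $3\lambda s_i$ on
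  $E_{i,c}$. So~\eqref{eq:near} for $(i,c)$ gives
  \[
    \theta_j(y) > 3\lambda s_i - \lambda(2s_i + \lambda\eta) \ge \lambda s_i/2 \ge s_i/2,
  \]
  a contradiction.
\end{proof}

\section{Averaging, unions and correspondences}\label{sec:proofs-three}

\subsection{Proof of Proposition~\ref{prop:averaging}}

\begin{proof}
  Write $Z := L/H$ and $\widehat Z := L \times_H \calp$. Let $W \subseteq k_a^{n_a}$, let
  $F^-$ be the sum of the blocks preceding $W$ in $k_a^{n_a}$, and let
  $F^+ := F^- \oplus W$. Let $\Gr$ be the Grassmannian of subspaces of $k_a^{n_a}$ of
  dimension $\dim F^- + 1$. Adding $F^-$ to a line embeds $\IP(W)$ into $\Gr$, equivariantly
  for $H$. For $z = gH$ put $\IP_z := g\IP(W) \subseteq \Gr$. The map
  $[g,\nu] \mapsto (gH,g\nu)$ identifies $\widehat Z$ with the closed subspace
  \[
    \{ (z,\nu) \in Z \times \Prob(\Gr) \mid \nu(\IP_z) = 1 \}.
  \]
  Metrize $\Prob(\Gr)$ by $d(\nu,\nu') := \sum_{i \ge 1} 2^{-i} |\nu(f_i) - \nu'(f_i)|$,
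  where the $f_i$ are dense in the unit ball of $C(\Gr)$. Then
  $d(\nu,\nu') \le \|\nu-\nu'\|$. Fix a metric on $Z$ and give $\widehat Z$ the maximum
  metric.

  There is a continuous map $\tau \colon Z \to \Prob(\Gr)$ with $\tau(z)(\IP_z) = 1$. Indeed,
  the compact group of linear isometries of $k_a^{n_a}$ acts transitively on the space of
  pairs $(gF^-,gF^+)$, and the stabilizer of $(F^-,F^+)$ in this group fixes a probability
  measure on $\IP(W)$. We let $\tau(gH)$ be the translate of this measure that corresponds
  to $(gF^-,gF^+)$. For a compactly supported $\mu \in \Prob(L)$ set
  \[
    \nu(\mu,z) := \int_L g \, \tau(g^{-1}z) \, d\mu(g).
  \]
  Then $(z,\nu(\mu,z)) \in \widehat Z$, and
  \[
    \nu(g\mu,gz) = g\nu(\mu,z), \qquad \|\nu(\mu,z) - \nu(\mu',z)\| \le \|\mu-\mu'\|.
  \]
  For compact $K \subseteq L$ the map $\nu$ is continuous on $\Prob(K) \times Z$.

  Let $N := \mult(\widehat Z) < \infty$, and let $M \subseteq L$ and $C \subseteq Z$ be
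  compact. The preimage $\widehat C \subseteq \widehat Z$ of $C$ is compact. Choose a labeling
  $\widehat p$ that is $(M,N)$-fine at all its points. By Lebesgue's lemma there is $\e > 0$
  such that the open $2\e$-ball in $\widehat Z$ around any point of $\widehat C$ is a
  witness. Choose $m \colon Y \to \Prob(K)$ as in the definition of uniform amenability, for
  $MM^{-1}$ and $\e$. Define
  \[
    p(y,z) := \widehat p\bigl(y,(z,\nu(m_y,z))\bigr).
  \]

  Let $z \in C$. As $\Prob(M^{-1}K)$ is compact, $z$ has an open neighborhood $U$ inside its
  $\e$-ball such that $d(\nu(\mu,z'),\nu(\mu,z)) < \e$ for all $z' \in U$ and all
  $\mu \in \Prob(M^{-1}K)$. Let $x \in X$. For $g \in M$ with $gx \in Y$ put
  $\mu_g := g^{-1} m_{gx} \in \Prob(M^{-1}K)$. We may assume that there is such an element,
  say $g_0$. Then $\|\mu_g - \mu_{g_0}\| < \e$ for all such $g$. For $z' \in U$ we have
  \[
    p(gx,gz') = \widehat p\bigl(gx, \, g \cdot (z',\nu(\mu_g,z'))\bigr),
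  \]
  and $(z',\nu(\mu_g,z'))$ lies in the open $2\e$-ball $\widehat U$ around
  $(z,\nu(\mu_{g_0},z)) \in \widehat C$. Thus $p[M,x,U] \subseteq \widehat p[M,x,\widehat U]$,
  which has at most $N$ elements.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:union}}

\begin{proof}
  The set of points at which a labeling is $(M,N)$-fine is open. Moreover, for $g_0 \in M$
  we have $p[M,x,g_0^{-1}U] \subseteq p[MM^{-1},g_0x,U]$. So a labeling that is
  $(MM^{-1},N)$-fine at some point of $Mz$ is $(M,N)$-fine at $z$.

  Let $N_0 := \mult(T_0;Z)$ and $N_1 := \mult(T \setminus T_0;Z)$ be finite, and let
  $M \subseteq L$ and $C \subseteq T$ be compact. Choose $p_0$ that is $(MM^{-1},N_0)$-fine
  on the compact set $MC \cap T_0$. This set has an open neighborhood $O$ in $Z$ such that
  $p_0$ is $(MM^{-1},N_0)$-fine on $\overline O$. Choose $p_1$ that is $(MM^{-1},N_1)$-fine
  on the compact set $MC \setminus O \subseteq T \setminus T_0$. Let $p$ agree with $p_0$ on
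  $Y \times O$ and with $p_1$ elsewhere.

  Let $z \in C$. If $Mz$ meets $\overline O$, then $p_0$ is $(M,N_0)$-fine at $z$. If not,
  then $MU \cap O = \emptyset$ for small neighborhoods $U$ of $z$. In both cases, for small
  $U$, the labeling $p_0$ contributes at most $N_0$ elements to each $p[M,x,U]$. Similarly,
  either $Mz$ meets $MC \setminus O$ and $p_1$ is $(M,N_1)$-fine at $z$, or
  $MU \subseteq O$ for small $U$. Hence $p$ is $(M,N_0+N_1)$-fine at $z$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:corr}}

\begin{proof}
  Let $T \xleftarrow{\pi} Q \xrightarrow{\varphi} Z'$ be the correspondence and let
  $N := \mult(Z') < \infty$. Let $M \subseteq L$ and $\emptyset \ne C \subseteq T$ be compact.
  Fix a metric $d_Z$ on $Z$. As $Q' := \pi^{-1}(MC)$ is compact,
  Lemma~\ref{lem:basics}~\ref{basics:unif} provides a Borel map $\sigma \colon Z \to Q'$
  with $d_Z(z,\pi\sigma(z)) = d_Z(z,MC)$. Choose a labeling $p'$ over $Z'$ that is
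  $(M,N)$-fine on $\varphi(Q')$, and set $p(y,z) := p'(y,\varphi\sigma(z))$.

  Let $z \in C$. Choose a witness $U'_\xi$ for $p'$ at $\varphi(\xi)$ for each
  $\xi \in \pi^{-1}(z)$. We claim that $z$ has a neighborhood $U$ with
  \[
    g^{-1} \varphi\sigma(gz') \in \bigcup\nolimits_\xi U'_\xi
    \qquad \text{for all } g \in M, \ z' \in U.
  \]
  Otherwise this fails for sequences $z_i \to z$ and $g_i \in M$. We may assume that
  $g_i \to g$ and $\sigma(g_i z_i) \to \zeta \in Q'$. Since $g_i z_i \to gz \in MC$, we get
  $\pi(\zeta) = gz$. So $\xi := g^{-1}\zeta$ lies in $\pi^{-1}(z)$, and
  $g_i^{-1}\varphi\sigma(g_i z_i) \to \varphi(\xi) \in U'_\xi$. This contradiction proves
  the claim. It follows that $p[M,x,U] \subseteq \bigcup_\xi p'[M,x,U'_\xi]$, which has at
  most $\kappa N$ elements.
\end{proof}

\section{Measures on projective space}\label{sec:measures}

In this section we prove Proposition~\ref{prop:measures}. Let $k$ be the field over which $W$
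is defined.

\subsection{Heavy subspaces}
Set $t_{n-1} := 1/2$ and $t_{d-1} := t_d^2/4$. A subspace $E \subseteq W$ of dimension $d$
with $0 < d < n$ is \emph{heavy} for $\nu \in \calp$ if $\nu(\IP(E)) \ge t_d$. For $d < n$
let $\calp_d$ be the set of all $\nu$ with a heavy subspace of dimension at most $d$, and let
$\calp_n := \calp$. The function $(\nu,E) \mapsto \nu(\IP(E))$ is upper semicontinuous,
because incidence is a closed relation. As Grassmannians are compact, the invariant sets
$\calp_d$ are closed.

\begin{lemma}\label{lem:heavy}
  For $0 < d < n$ there is a $(2/t_d)$-correspondence from
  $\calp_d \setminus \calp_{d-1}$ to $\GL(W)/J_d$.
\end{lemma}

\begin{proof}
  Let $Q$ be the set of pairs $(\nu,E)$ where $\nu \in \calp_d \setminus \calp_{d-1}$ and
  $E$ is heavy for $\nu$ and of dimension $d$. It is closed in the product of
  $\calp_d \setminus \calp_{d-1}$ and the compact space $\GL(W)/J_d$, and it projects onto
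  the first factor. Suppose that a fiber contains $m := 2/t_d$ subspaces. Their pairwise
  intersections are zero or not heavy, so they have mass at most $t_{d-1}$. The mass of their
  union is then at least $m t_d - m^2 t_{d-1}/2 = 3/2$, which is absurd.
\end{proof}

\subsection{Measures without heavy subspaces}
Let $\calp^\circ := \calp \setminus \calp_{n-1}$. For $\nu \in \calp^\circ$ every proper
subspace has mass less than $1/2$. The next lemma is Furstenberg's argument
from~\cite{Fur}.

\begin{lemma}\label{lem:proper}
  The group $\PGL(W)$ acts properly on $\calp^\circ$.
\end{lemma}

\begin{proof}
  Suppose that $\nu_i \to \nu$ and $g_i\nu_i \to \nu'$ in $\calp^\circ$, with
  $g_i \in \GL(W)$. After scaling and passing to a subsequence, the $g_i$ converge to an
  endomorphism $f \ne 0$. We must show that $f$ is invertible. Suppose not. Let $O$ be open
  and relatively compact in $\IP(W) \setminus \IP(\ker f)$, and let $F$ be a closed
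  neighborhood of $\IP(f(W))$. Then $g_i O \subseteq F$ for large $i$, and therefore
  \[
    \nu'(F) \ge \limsup (g_i\nu_i)(F) \ge \liminf \nu_i(O) \ge \nu(O).
  \]
  Hence $\nu'(\IP(f(W))) \ge 1 - \nu(\IP(\ker f)) > 1/2$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:norms}
  For some $\kappa$ there is a $\kappa$-correspondence from $\calp^\circ$ to
  $\GL(W)/\CO(W)$.
\end{lemma}

\begin{proof}
  Let $\overline G := \PGL(W)$. By Lemma~\ref{lem:proper} there is a cut-off function
  \cite[Ch.~VII, \S2, no.~4]{BouInt}. This is a continuous function
  $\phi \colon \calp^\circ \to [0,\infty)$ that is not identically zero on any orbit, and
  whose support has compact intersection with the saturation of any compact set. For $\nu$
  in a compact set, the functions $g \mapsto \phi(g^{-1}\nu)$ are thus supported in a common
  compact subset of $\overline G$. The norm
  \[
    \|w\|_g := |\det g|^{1/n} \, \|g^{-1}w\|
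  \]
  on $W$ depends only on the class of $g$ in $\overline G$, and
  $\|hw\|_{hg} = |\det h|^{1/n} \|w\|_g$. Define
  \[
    \|w\|_\nu := \Bigl( \int_{\overline G} \phi(g^{-1}\nu) \, \|w\|_g^2 \, dg \Bigr)^{1/2}
    \qquad \text{or} \qquad
    \|w\|_\nu := \sup_{g \in \overline G} \phi(g^{-1}\nu) \, \|w\|_g,
  \]
  according to whether $k$ is archimedean or not. This is a Euclidean or an ultrametric norm,
  respectively. It is continuous in $\nu$, uniformly on the unit sphere of $W$, and
  $\|hw\|_{h\nu} = |\det h|^{1/n} \|w\|_\nu$. So its homothety class is a continuous
  equivariant function of $\nu$.

  If $k$ is archimedean, then $\GL(W)/\CO(W)$ is the space of homothety classes of Euclidean
  norms, and we are done with $\kappa = 1$.

  Let $k$ be non-archimedean, with residue field of order $q$. On homothety classes of norms
  consider the invariant metric
  \[
    \Delta(\|\cdot\|',\|\cdot\|'') := \log \sup_{w \ne 0} \frac{\|w\|'}{\|w\|''}
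    + \log \sup_{w \ne 0} \frac{\|w\|''}{\|w\|'}.
  \]
  The discrete set $\GL(W)/\CO(W)$ consists of the classes of the $\|\cdot\|_g$, that is, of
  the norms defined by lattices. Its $\Delta$-balls are finite, since bounding
  $\|g\| \|g^{-1}\|$ confines $g$ to a compact subset of $\overline G$. Let $\kappa$ be the
  size of its closed balls of radius $2\log q$. Let $Q$ be the closed invariant set of all
  pairs $(\nu,g\CO(W))$ with $\Delta(\|\cdot\|_\nu,\|\cdot\|_g) \le \log q$. Over a compact
  set of $\nu$ only finitely many cosets occur, and over a single $\nu$ at most $\kappa$. At
  least one occurs, because the closed unit ball of $\|\cdot\|_\nu$ is a lattice whose norm
  lies between $\|\cdot\|_\nu$ and $q\|\cdot\|_\nu$.
\end{proof}

Lemmas~\ref{lem:heavy} and~\ref{lem:norms} prove Proposition~\ref{prop:measures}. The proof
of Theorem~\ref{thm:main} is now complete.

\section{Hyperfiniteness}\label{sec:hyperfinite}

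\begin{proof}[Proof of Corollary~\ref{cor:actions}]
  We follow the argument of~\cite{CJMST}. Let $Y_1 \subseteq Y_2 \subseteq \dots$ be the
  given sets. By Theorem~\ref{thm:main} we have $\asdim_B(Y_j) \le N$ for all $j$. Let $S$ be
  a complete lacunary section, see Lemma~\ref{lem:basics}~\ref{basics:section}, and put
  $S_j := S \cap Y_j$. Fix a Borel linear order on $S$, and compact sets
  $M_1 \subseteq M_2 \subseteq \dots$ with union $G$.

  We construct Borel maps $f_j \colon S \to S$ and compact sets $K_j \subseteq G$ with
  $f_j(x) \in K_j x$ for all $x$ and $f_j(S_i) \subseteq S_i$ for all $i \ge j$. Let $f_0$ be
  the identity. Given $f_{j-1}$, let $F$ be an equivalence relation on $Y_j$ as in the
  definition of $\asdim_B$, for the compact set $K_{j-1}M_j$. Its restriction to $S_j$ has
  finite classes. Let $p_j \colon S \to S$ send each point of $S_j$ to the least point of its
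  class in $S_j$, and fix all other points. Then $f_j := p_j \circ f_{j-1}$ has the required
  properties.

  The relations $f_j(x) = f_j(x')$ have finite classes and increase with $j$. So their union
  $F_\infty$ is hyperfinite. Consider $N+2$ points of $S$ in one orbit $Gx$. For large $j$
  they lie in $S_j \cap M_j x$. Their images under $f_{j-1}$ lie in
  $S_j \cap K_{j-1}M_j x$, so two of them have the same image under $f_j$. Hence each orbit
  contains at most $N+1$ classes of $F_\infty$. By
  Lemma~\ref{lem:basics}~\ref{basics:hyperfinite} the orbit relation is hyperfinite on $S$.
  The assertions now follow from Lemma~\ref{lem:basics}~\ref{basics:section}
  and~\ref{basics:hyperfinite}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
  Call a locally compact group \emph{good} if all its Borel actions are essentially
  hyperfinite. Amenable linear groups are good by Corollary~\ref{cor:actions}. We note three
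  permanence properties.

  Quotients of good groups are good. If $K \subseteq G$ is compact and normal and $G/K$ is
  good, then so is $G$, since $X \to K \backslash X$ is a Borel reduction of the orbit
  relations. If $G$ has a good open subgroup $G'$ of finite index, then $G$ is good. To see
  this, take a complete lacunary section $S$ for $G'$. The orbit relation of $G'$ is
  hyperfinite on $S$ and has finite index in the orbit relation of $G$ on $S$. So
  Lemma~\ref{lem:basics}~\ref{basics:hyperfinite} applies.

  Let $G$ be almost connected and amenable. By the Gleason--Yamabe theorem~\cite{MZ}, its
  quotient by some compact normal subgroup is a Lie group with finitely many components. By
  the permanence properties it suffices to treat the universal cover of a connected amenable
  Lie group. By Lemma~\ref{lem:Lie} this cover is amenable and linear modulo a compact normal
  subgroup.
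\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:homogeneous}]
  Let $\sigma \colon G/H \to G$ be a Borel section. Then $z \mapsto \sigma(z)^{-1}\Gamma$ is
  a Borel reduction from the orbit relation of $\Gamma$ on $G/H$ to that of $H$ on
  $G/\Gamma$, as both kinds of orbits correspond to double cosets. Now apply
  Corollary~\ref{cor:groups} to $H$ and use
  Lemma~\ref{lem:basics}~\ref{basics:hyperfinite}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
  For every quasi-invariant probability measure the orbit relation is amenable and the
  stabilizers are amenable. So the action is amenable in the sense of Zimmer for every such
  measure, see~\cite{AEG} or~\cite[Cor.~5.3.33]{AR}. For continuous actions of countable
  groups on locally compact spaces this implies topological
  amenability~\cite[Thm.~3.3.7]{AR}. Now apply Corollary~\ref{cor:actions}.
\end{proof}

\appendix

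\section{Amenable Lie groups}

\begin{lemma}\label{lem:Lie}
  Let $G$ be the universal cover of a connected amenable Lie group. Then $G$ is amenable and
  admits a proper continuous homomorphism to some $\GL_n(\IR) \times \GL_m(\IR)$.
\end{lemma}

\begin{proof}
  Let $\mathfrak g = \mathfrak s \oplus \mathfrak r$ be a Levi decomposition. A connected Lie
  group is amenable if and only if it is compact modulo its
  radical~\cite[Cor.~4.1.9]{Zimmer}. So $\mathfrak s$ is of compact type, the corresponding
  subgroup $G_{\mathfrak s}$ is compact by Weyl's theorem, and $G$ is amenable. The ideal
  $\mathfrak n := [\mathfrak g,\mathfrak r]$ is nilpotent. The commutator subgroup
  $G' = G_{\mathfrak s} \exp(\mathfrak n)$ is closed, and $G/G'$ is a vector group.

  By Ado's theorem~\cite[Ch.~I, \S7]{BouLie} there is a faithful representation of
  $\mathfrak g$ in which $\mathfrak n$ acts by nilpotent matrices. It integrates to
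  $\pi \colon G \to \GL_n(\IR)$. For $\xi \in \mathfrak n$ the matrix
  $d\pi(\xi) = \log \pi(\exp \xi)$ is a fixed polynomial in $\pi(\exp \xi)$. So $\pi$ is
  proper on $\exp(\mathfrak n)$, and hence on $G'$. Let $\pi'$ be the projection to $G/G'$
  followed by a closed embedding into the diagonal matrices of some $\GL_m(\IR)$. If
  $(\pi(g_i),\pi'(g_i))$ is relatively compact, then $g_i = h_i g_i'$ with $(h_i)$ relatively
  compact and $g'_i \in G'$. Then $(\pi(g'_i))$ is relatively compact, and so are $(g'_i)$
  and $(g_i)$.
\end{proof}

\section{Basics about Borel actions}

\begin{lemma}\label{lem:basics}
  Let $G$ be a locally compact group and let $X$ be a Borel $G$-space.
  \begin{enumerate}
  \item\label{basics:model} $X$ is isomorphic to an invariant Borel subset of a compact
    metrizable $G$-space. In particular, stabilizers are closed, and
    $\{(x,x') \mid x' \in Kx\}$ is Borel for compact $K \subseteq G$. If $K$ is a compact
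    normal subgroup, then $K \backslash X$ is a Borel $G/K$-space;
  \item\label{basics:induced} if $G$ is a closed subgroup of $L$, then $L \times_G X$ is a
    Borel $L$-space that contains $X$ as a Borel $G$-subspace, and
    $gX \cap X = \emptyset$ for $g \in L \setminus G$;
  \item\label{basics:unif} a Borel subset of a product of Polish spaces has Borel projection
    to the first factor, and contains the graph of a Borel function on this projection, in
    each of the following cases: all sections are countable; all sections are compact; all
    sections have positive measure for a fixed probability measure;
  \item\label{basics:section} there is a \emph{complete lacunary section}, i.e., a Borel set
    $S \subseteq X$ that meets every orbit and satisfies $Ux \cap S = \{x\}$ for all
    $x \in S$ and some fixed neighborhood $U$ of $e$. For compact $K$ the sets $Kx \cap S$
    have bounded finite size, and the orbit relation is Borel reducible to its restriction to
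    $S$;
  \item\label{basics:color} a Borel graph of bounded degree has a proper Borel coloring with
    finitely many colors;
  \item\label{basics:hyperfinite} a Borel equivalence relation with countable classes is
    hyperfinite if it is essentially hyperfinite, or if it has a hyperfinite subrelation that
    divides each class into finitely many classes.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For~\ref{basics:model} see~\cite[Thm.~2.1.19]{Zimmer}, for~\ref{basics:induced}
  see~\cite[Thm.~2.3.5]{BK}, and for~\ref{basics:unif}
  see~\cite[18.10, 28.8, 18.7]{Kechris}. The existence of $S$ in~\ref{basics:section} is the
  main result of~\cite{Kechris92}. To bound $|Kx \cap S|$, cover $K$ by finitely many sets
  $K'$ with $K'(K')^{-1} \subseteq U$; each $K'x$ contains at most one point of $S$. The
  reduction then comes from~\ref{basics:unif}. Assertion~\ref{basics:color}
  is~\cite[Prop.~4.6]{KST}, and~\ref{basics:hyperfinite} is contained
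  in~\cite[Prop.~1.3]{JKL}.
\end{proof}

\begin{lemma}\label{lem:centers}
  Let $X$ be a Borel $L$-space and $R > 0$. There are finitely many Borel sets
  $S_\gamma \subseteq X$ such that $X = \bigcup_\gamma B_1 S_\gamma$, and distinct points of
  the same $S_\gamma$ have distance greater than $2R$.
\end{lemma}

\begin{proof}
  Call a set \emph{separated} if its distinct points have distance at least $1/2$. Let $S$ be
  a complete lacunary section and let $\Lambda \subseteq L$ be countable and dense. Each $gS$
  is lacunary, so the graph on $gS$ given by $0 < d_X < 1/2$ has bounded degree. By
  Lemma~\ref{lem:basics}~\ref{basics:color}, $\Lambda S$ is a union of separated Borel sets
  $T_1,T_2,\dots$. Go through these in turn, and keep the points of $T_i$ whose distance from
  all points kept so far is at least $1/2$. By Lemma~\ref{lem:basics}~\ref{basics:unif} this
  produces a separated Borel set $S'$, and $\Lambda S \subseteq B_{1/2}S'$. As $\Lambda S$ is
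  $d_X$-dense, $X = B_1 S'$. Since $S'$ is lacunary, the graph on $S'$ given by
  $0 < d_X \le 2R$ has bounded degree. Let the $S_\gamma$ be the color classes of a finite
  Borel coloring of it.
\end{proof}

\end{document}
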